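\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\floor}[1]{\left\lfloor#1\right\rfloor}
\newcommand{\ceil}[1]{\left\lceil#1\right\rceil}
\newcommand{\E}{\mathbb{E}}
\def\eps{\epsilon}

\begin{document}

\title{\Large Tight Lower Bounds for Distributed Sketching of\\
Maximal Matchings and Independent Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  In distributed graph sketching, every vertex of an $n$-vertex graph
  broadcasts a short message about its neighborhood, and a referee must
  solve a problem on the graph from these messages.  For maximal
  matching and maximal independent set, \cite{AKO20} showed that
  messages of $n^{1/2-o(1)}$ bits are necessary, and left open whether
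  the trivial bound of $n$ bits can be beaten.  We determine the message
  length of both problems for one round and, up to logarithmic factors,
  for two.

  First, we show that one round requires $\Omega(n)$ bits, so the
  trivial protocol is optimal.  The same proof shows that an
  $\alpha$-approximate matching requires $\Omega(n/\alpha^2)$ bits.

  Second, we show that two rounds require $\Omega(\sqrt n)$ bits,
  matching known protocols.  For any constant number $r \ge 3$ of rounds
  we obtain $\Omega(n^{8/4^r})$ bits.  The previous bound for $r\ge 2$
  was $\Omega(n^{1/20^{r+1}})$~\cite{AKZ22}.
\end{abstract}

\section{Introduction}

In distributed graph sketching, the input is a graph on $n$ labeled
vertices, and each vertex is a player who knows only its own label and
the labels of its neighbors.  In each of $r$ rounds, all players
simultaneously write $s$ bits on a blackboard that everyone can read.  A
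referee then produces an output from the blackboard.  We allow public
randomness, ask for success with probability $2/3$ on every graph, and
call $s$ the \emph{bandwidth}.  The case $r=1$ is the sketching model
of~\cite{BMN11,AGM12}, and the general case is known as the broadcast
congested clique.  Bandwidth $n$ is enough to write down the whole graph.

Every edge is known to two players, and this overlap is powerful.  It
lets the referee find a spanning forest in one round with bandwidth
$O(\log^3 n)$~\cite{AGM12}, although no player knows which of its edges
are bridges.  That bound is optimal~\cite{NY19,Yu21};
see~\cite{RT26,HL26} for recent work on deterministic protocols.

How much does the overlap help in finding a maximal matching or a maximal
independent set (MIS)?  For \emph{linear} sketches it does not help
much, by lower bounds for graph streams~\cite{AKLY16,DK20,ACK19,CDK19}.
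For general one-round protocols, Assadi, Kol and Oshman~\cite{AKO20}
showed that the optimal bandwidth of both problems satisfies
\begin{align}\label{eq:gap}
  n^{1/2-o(1)} \;\le\; s \;\le\; n,
\end{align}
and left this gap as an open problem.

Our main theorem closes the gap in~\eqref{eq:gap}: both problems require
$s = \Omega(n)$.  The proof uses an indexing reduction, as does the communication complexity
technique that Kamath, Karmalkar and Price~\cite{KKP19}, building
on~\cite{DIPW10}, used for compressed sensing.  There, Alice sketches a
signal made of layers at rapidly increasing scales.  Bob removes the
outer layers and runs the recovery algorithm, and thereby solves
{\sf Augmented Indexing}.  Bob can change the sketched input only because
the sketch is linear.  Our sketches are arbitrary, so our reduction
cannot rely on linearity.

Our second result concerns more rounds.  As noted in~\cite{AKO20}, the
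sampling algorithms of~\cite{LMSV11,GGK18} solve both problems in two
rounds with bandwidth $\widetilde O(\sqrt n)$.  The best lower bound we
know of is due to Assadi, Kol and Zhang~\cite{AKZ22}, who showed that $r$
rounds require
\begin{align}\label{eq:akz}
  s = \Omega\big(n^{1/20^{r+1}}\big).
\end{align}
For two rounds this is $n^{1/8000}$, and we improve it to
$\Omega(\sqrt n)$.  For $r \ge 3$ we improve the exponent
in~\eqref{eq:akz} to $8/4^r$.  We do not settle that case: iterating the
sampling algorithms only gives bandwidth $\widetilde O(n^{1/r})$.

Stronger tradeoffs for many rounds are known for bipartite matching when
only one side of the graph may speak~\cite{BO17}.  In that model each
edge is known to a single player, so the bounds do not apply here.

\section{Proof overview}

Both results hide one random edge inside a larger graph, in such a way
that a solution reveals whether the edge is present.  We begin with a
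single layer of hiding and then stack several.

\subsection{Lower bound for one round.}

Alice holds a random $N \times N$ bipartite graph $X$.  Bob holds a left
vertex $i$ and a right vertex $j$, and wants the bit $X_{ij}$.  Call the
other vertices \emph{fillers}.  Bob would like to attach the fillers to
some new vertices so that they stop interfering with $i$ and $j$.  For
MIS, he builds a second instance of his own and joins its fillers to all
of Alice's.  An independent set must then avoid the fillers of one
instance, and a maximal one reveals the hidden bit of that instance.  For
matching, he adds so many other pairs that the fillers can be matched to
only a few of them.

Bob cannot update a nonlinear sketch when he adds these edges.  However,
each of Alice's vertices has only \emph{two} possible final
neighborhoods, one if it is a filler and one if it is not.  So Alice
sends both sketches of every vertex.  From these $4Ns$ bits Bob can
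assemble the blackboard for any of the $N^2$ pairs $(i,j)$, and so
$4Ns = \Omega(N^2)$.  This gives:

\begin{theorem}\label{thm:one}
  Any one-round protocol for maximal matching or for MIS has bandwidth
  $\Omega(n)$.  Any one-round protocol that outputs a matching of at
  least $1/\alpha$ times the maximum size has bandwidth
  $\Omega(n/\alpha^2)$.
\end{theorem}

The two attachments are not new.  Joining two instances appears
in~\cite{CDK19,AKO20}, and sharing a few vertices among many instances
appears in~\cite{ANRW15,AKLY16,AKO20}.  The analysis of~\cite{AKO20}
makes the shared vertices so rare that all their messages together are
negligible, and this costs a square root.  Sending two sketches per
vertex avoids that cost.

\subsection{Lower bounds for more rounds.}

We now hide the whole one-round instance $H$ among a new and much larger
set of fillers, and repeat, as in the round elimination arguments
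of~\cite{MNSW98,ANRW15,AKZ22}.  The random edges from a vertex of $H$ to
the new fillers form its \emph{mask}.  The first round can reveal which
vertices belong to $H$, but the masks keep it from revealing their roles
in $H$.

The difficulty is that the fillers keep speaking.  In the second round
they may disclose the masks, and then the first-round messages become
informative after all.  We show that this comes one round too late.  Once
some random fillers have been exposed, the mask of a vertex is nearly
independent of the other masks, given the first round and the vertex's
neighbors in $H$.  So the first round can be sampled in advance.  Each
vertex of $H$ then chooses a mask that explains its message, and names
that mask along with its next message.  This loosely resembles
subtracting an outer layer in~\cite{KKP19}.

If $H$ has $k \ge s$ vertices and there are about $N$ fillers, doing this
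for one vertex costs about $k/\sqrt N$ in total variation.  For two
rounds we need it only for the two endpoints of the hidden edge, so
$N = O(k^2) = O(s^2)$ suffices.  For each further round we need it for
all $k$ vertices, and take $N = O(k^4)$.

\begin{theorem}\label{thm:multi}
  Any two-round protocol for maximal matching or for MIS has bandwidth
  $\Omega(\sqrt n)$.  For $r \ge 3$, any $r$-round protocol for either
  problem with bandwidth $s \ge \log n$ has
  $s \ge 2^{-O(r)}\, n^{8/4^r}$.
\end{theorem}

Exposing random variables to remove correlations is an idea
from~\cite{Mon08,RT12}.  Naming a sample by its index in a public list is
the usual rejection sampling protocol; see~\cite{HJMR07}.

\section{Lower bound proof for one round}

In this section we define the hard graphs for every number of rounds,
reduce both problems to guessing a hidden bit, and prove
Theorem~\ref{thm:one}.

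\paragraph{Notation.}
Logarithms are base $2$, and constants in $O(\cdot)$ are absolute.  We
write $A \approx_\eps B$ if $A$ and $B$ are within total variation
distance $O(\eps)$.  The \emph{entries} of a graph $X$ are the indicators
of its possible edges, and the \emph{row} $X_v$ consists of the entries
at $v$.  Private coins may be made public.  A protocol for $n$ vertices
gives one for fewer vertices, by adding isolated ones.

\paragraph{The Augmented Indexing bound.}
In {\sf Augmented Indexing}, Bob wants one bit of Alice's string and
knows all the later bits.  We use the standard lower
bound~\cite{MNSW98,DIPW10} in the following form.

\begin{lemma}\label{lem:index}
  Let $X$ be a string of independent bits and $W$ a random variable.
  Let $S$ be a random set of positions, independent of $(X,W)$, that
  contains each position with probability at most $q$.  Then
  $I(X_S; W \mid S) \le q\, I(X;W)$.
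\end{lemma}
\begin{proof}
  By independence and the chain rule, the numbers $I(X_e; W, X_{>e})$
  sum to $I(X;W)$.  For the same reason, their sum over $e \in S$ is at
  least $I(X_S;W)$ for each fixed $S$.  Now average over $S$.
\end{proof}

\paragraph{Padding.}
Let $H$ be a $c$-partite graph on $K = K_1 \cup \dots \cup K_c$.  Take
disjoint sets of labels $V_1,\dots,V_c$, called \emph{pools}, each of
size $N \ge \abs{K}$, and let $V$ be their union.  An \emph{environment}
is a fixed graph on a further vertex set $E$, together with a fixed set
$D_v \subseteq E$ for every $v \in V$.  The \emph{padding} of $H$ is the
following random graph on $V \cup E$.
\begin{enumerate}
  \item Choose a uniformly random injection $\iota : K \to V$ with
    $\iota(K_a) \subseteq V_a$ for each $a$.  The vertices of
    $V \setminus \iota(K)$ are the fillers.
  \item Choose a uniformly random $c$-partite graph $X$ on the pools, and
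    replace its induced subgraph on $\iota(K)$ by $H$.
  \item Add the graph on $E$, and join each filler $v$ to $D_v$.
\end{enumerate}

Fix a protocol and its coins.  For $v \in V$ and a neighborhood
$z \subseteq V$, let
\[
  f_v(z) \in \{0,1\}^{2s}
\]
be the pair of first-round messages that $v$ sends on the neighborhoods
$z$ and $z \cup D_v$.  From now on, the \emph{sketch} of $v$ means $f_v$
applied to its actual neighborhood in $V$.  The functions $f_v$ do not
depend on $\iota$ or $H$.  The neighborhoods of the vertices in $E$ are
determined by $\iota$, so $\iota$ and the sketches determine the first
round of the blackboard.

\paragraph{Towers.}
Let $H_0$ consist of two vertices, in different parts, that are adjacent
exactly when a uniformly random bit $b$ is $1$.  A \emph{tower} of height
$r$ is a sequence $H_0,\dots,H_r$ in which $H_\ell$ is a padding of
$H_{\ell-1}$, with pool size $N_\ell$ and a fixed environment.  We
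require a fixed partition of the vertices of each $H_\ell$ into parts
that contain no edges, whichever vertices are fillers.  It is this
partition that is used in the next padding.  Let $k_\ell$ be the number
of vertices of $H_\ell$.

Suppose a protocol is run on $H_r$.  An \emph{observer} sees the
blackboard, the coins, and the $r$ injections.  The protocol has
\emph{advantage} $\eps$ if the observer's best guess of $b$ is correct
with probability $1/2+\eps$.

\begin{lemma}\label{lem:one}
  For a one-round protocol on a tower of height one, the mutual
  information between $b$ and the observer's view is at most $4s/N_1$.
\end{lemma}
\begin{proof}
  Fix the coins.  Since $b$ is uniform, the graph $Y$ induced on the two
  pools is a uniformly random bipartite graph, independent of $\iota$.
  The bit $b$ is the entry of $Y$ that $\iota$ selects, uniformly among
  the $N_1^2$ entries.  The sketches form a string $W$ of $4sN_1$ bits
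  that depends only on $Y$, and the view is a function of $(W,\iota)$.
  Apply Lemma~\ref{lem:index}.
\end{proof}

\paragraph{The hard graphs.}
For each problem we define random graphs $G_0,\dots,G_r$, with
$G_0 = H_0$.  The copies of $G_0$ inside $G_\ell$ are its \emph{hidden
pairs}.  We again write $k_\ell$ for the number of vertices.  The
parameters $N_\ell \ge k_{\ell-1}$ will be chosen later.

For matching, $G_\ell$ is bipartite.  Take the disjoint union of
independent copies of $G_{\ell-1}$, using the fewest copies that give at
least $40rN_\ell$ hidden pairs.  Add $N_\ell - k_{\ell-1}/2$ new fillers
to each side.  Make each left--right pair that contains a new filler an
edge independently with probability $1/2$, and permute the labels on each
side at random.  Each level contributes at most $1/(20r)$ fillers per
hidden pair.  So $G_\ell$ has at most $1/20$ fillers per hidden pair in
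total, and $k_\ell = O(rN_\ell)$.

For MIS, take two independent copies of $G_{\ell-1}$ and pad each one
separately, with pool size $N_\ell$ and an empty environment.  Then join
every new filler of the first half to every new filler of the second.
The pools make $G_\ell$ a $2^{\ell+1}$-partite graph, and
$k_\ell = 2^{\ell+1} N_\ell$.

\begin{lemma}\label{lem:reduction}
  A protocol that solves either problem on the corresponding $G_r$ with
  probability $2/3$ has advantage at least $2^{-r}/6$ on some tower with
  the same $N_\ell$ and $k_\ell$ and with at most $2^{r+1}$ parts.
\end{lemma}
\begin{proof}
  Specify a hidden pair by choosing one copy at each level, and condition
  on everything off this path, as follows.  For MIS, condition on the
  other half, and let every $D_v$ be the set of its new fillers.  For
  matching, condition on the other copies and their labels.  For each of
  the $2N_\ell$ remaining labels $v$, draw a uniformly random set $D_v$
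  of opposite-side vertices in the other copies, to be used if $v$ is a
  filler, and condition on these sets too.  In both cases we obtain a
  tower, whose observer knows the labeling at every level of $G_r$.  It
  is therefore enough to guess the bit of some fixed hidden pair from the
  output and the labelings.

  For matching, guess $1$ exactly when the pair is in the output.  A
  vertex of a hidden pair is adjacent only to fillers and possibly to its
  partner.  So if the output is a maximal matching, the guess is correct
  unless one of the two vertices is matched to a filler.  That happens to
  at most $1/20$ of the pairs.  Some pair is thus guessed correctly with
  probability at least $2/3 - 1/20 > 1/2 + 1/12$.

  For MIS, a correct output avoids the new fillers of one half.  The copy
  of $G_{r-1}$ in that half has no other outside neighbors, so the output
  restricts to an MIS of this copy.  Descending in this way, we reach a
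  hidden pair on which the output is an MIS, and this reveals its bit.
  If the descent gets stuck, choose a pair and a guess arbitrarily.  The
  probability of a correct guess exceeds that of a wrong one by at least
  $1/3$, and one of the $2^r$ pairs accounts for at least $2^{-r}/3$ of
  this difference.  For that pair, use the guess when the descent ends
  there, and flip a coin otherwise.
\end{proof}

\paragraph{Lower bound.}
The one-round theorem follows from the last two lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:one}]
  Take $r=1$ and $N_1 = \Theta(n)$ with $k_1 \le n$.
  Lemma~\ref{lem:reduction} gives advantage at least $1/12$, while
  Lemma~\ref{lem:one} and Pinsker's inequality bound the advantage by
  $O(\sqrt{s/N_1})$.  Hence $s = \Omega(n)$.

  For approximate matching, we may assume that $n/\alpha^2$ is large.
  Use the matching graph $G_1$, but with $t = \floor{n/3}$ hidden pairs
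  and $N_1 = \floor{t/(30\alpha)}$.  Except with probability
  $e^{-\Omega(t)}$, at least $t/3$ hidden pairs are edges.  So with
  probability at least $0.6$, the output is a valid matching that
  contains at least $t/(3\alpha) - 2N_1 \ge t/(4\alpha)$ hidden pairs.
  Let $S$ consist of $q = \ceil{t/(4\alpha)}$ hidden pairs, taken from
  the output when possible.  Let $p_e$ be the probability that pair $e$
  is an edge, given the blackboard, the coins and the labeling.  Then
  \[
    0.1\,q \le \E \sum_{e \in S} (p_e - 1/2)
    \le \Big( q \sum_{e} \E (p_e - 1/2)^2 \Big)^{1/2}
    = O\big(\sqrt{q t s/N_1}\big).
  \]
  The last step applies Pinsker's inequality and Lemma~\ref{lem:one} to
  each pair.  Revealing the environment of a pair, which is independent
  of its bit, can only add information.  Thus
  $s = \Omega(qN_1/t) = \Omega(n/\alpha^2)$.
\end{proof}

\section{Lower bound proof for more rounds}

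We first analyze the opening round on the padding of an arbitrary fixed
$c$-partite graph $H$, with the coins of the protocol fixed.  Let
$m \ge \max(\abs{K}, s, \log N)$ be an integer, and put
\[
  \delta = cm/\sqrt N .
\]
We may assume that $\delta$ is below a small constant, since otherwise
the estimates below are trivial.

\paragraph{Masks and exposed fillers.}
For $u \in K$, the mask $\Omega_u$ consists of the entries between
$\iota(u)$ and the fillers.  We write $\Omega_A = (\Omega_u)_{u \in A}$.
Independently in each pool, choose $t$ uniformly from
$\{0,\dots,\floor{N/4}-1\}$ and \emph{expose} $t$ uniformly random
fillers.  Let $\Lambda$ be the set of exposed fillers and $X_\Lambda$
their rows.  Equivalently, we may choose $\Lambda$ first and then choose
$\iota$ to avoid it.  Define
\[
  \Pi^\circ = (\iota, \Lambda, X_\Lambda, \text{sketches of the fillers}),
  \qquad
  \Pi = (\Pi^\circ, \text{sketches of } \iota(K)).
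\]
Then $\Pi$ determines the first round, and the joint distribution of
$(\Pi^\circ, \Omega_K)$ does not depend on $H$.

\paragraph{Overwriting random positions.}
Lemma~\ref{lem:index} shows that a short message says little about a few
random positions.  We also need that it barely changes when a
\emph{prescribed} pattern is written there.  This is close to the usual
one-way lower bounds for set disjointness, and we prove it in
Appendix~\ref{app:overwrite}.

\begin{lemma}\label{lem:overwrite}
  Let $y$ be a uniformly random string, and $\Phi$ a randomized map with
  $I(y;\Phi(y)) \le \sigma$.  Fix $h$ disjoint blocks of $g$ positions
  and a pattern $\pi \in \{0,1\}^h$.  Let $\Delta$ consist of an
  independent uniform position from each block, and let $y^\pi$ be $y$
  with $\pi$ written on $\Delta$.  Then, for
  $\eps = \sqrt{(h+\sigma)/g}$,
  \[
    y^\pi \approx_\eps y
    \qquad\text{and}\qquad
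    (\Delta, \Phi(y^\pi)) \approx_\eps (\Delta, \Phi(y)).
  \]
\end{lemma}

Choosing the blocks at random makes $\Delta$ a uniformly random tuple of
distinct positions in prescribed pools.  We will always have
$g = \Omega(N/m)$, $h = O(cm)$, and $\sigma = O(cs)$ on average over
whatever has been fixed.  By concavity, the average error is then
$O(\delta)$.

\paragraph{Changing the edges at a vertex.}
The first round hardly notices a change in the edges from one vertex of
$H$ into one part.

\begin{lemma}\label{lem:star}
  Suppose $H$ and $H'$ differ only in edges between $u \in K_a$ and a set
  $B \subseteq K_{a'}$, where $a' \ne a$.  Let
  $J = K \setminus (B \cup \{u\})$.  Then the distributions of
  $(\Pi, \Omega_J)$ under $H$ and under $H'$ are within total variation
  distance $O(\delta)$.
\end{lemma}
\begin{proof}
  Fix $\Lambda$, the restriction of $\iota$ to $J$, and the rows of $X$
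  at $\Lambda \cup \iota(J)$.  Call the other labels \emph{free}.  Each
  pool has at least $N/2$ of them.  For each $v \in B$, choose a block of
  $\floor{N/(2m)}$ free labels in $V_{a'}$, disjointly and at random, and
  fix these blocks.  It remains to choose $\iota(v)$ uniformly in its
  block, and $w = \iota(u)$ uniformly among the free labels of $V_a$.

  We form a string $W$ from $X$.  For each free label $p$, include
  $f_p(X_p)$.  If $p \in V_a$, also include $f_p$ of the row $X_p$ with
  its entries on $\iota(J)$ replaced by those of $u$ in $H$.  If $p$ is
  in the block of $v \in B$, do the same with $v$ in place of $u$.  The
  string $W$ has at most $4csN$ bits.  It is defined in the same way for
  $H$ and $H'$, and does not depend on $w$ or $\iota(B)$.

  Let $y$ be the part of row $w$ on the free labels of $V_{a'}$.  By
  Lemma~\ref{lem:index}, $I(y;W \mid w) \le 8cs$.  Now overwrite $y$ on
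  $\iota(B)$ with the pattern of edges from $u$ to $B$, before computing
  $W$.  Since pools contain no edges, $W$ then contains the true sketch
  of every free label.  The remaining sketches, and $\Omega_J$, are
  determined by $\iota$ and the fixed data, in the same way for $H$ and
  $H'$.  By Lemma~\ref{lem:overwrite}, both patterns give a distribution
  of $(\iota,W)$ within $O(\delta)$ of the one with no overwriting.
\end{proof}

\paragraph{Redrawing a mask.}
Let $\rho_u$ be the conditional distribution of $\Omega_u$ given
$\Pi^\circ$.  It does not depend on $H$.  To \emph{redraw} the mask of
$u$, sample $\Omega_u^*$ from $\rho_u$, conditioned on the event that
$\Omega_u^*$ and $H_u$ together give the sketch of $\iota(u)$ recorded in
$\Pi$.  This uses only $\Pi$ and the row $H_u$.  Here and below,
conditioning on an impossible event gives an arbitrary default value.

\begin{lemma}\label{lem:mask}
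  For every $H$ and $u \in K$, we have
  $(\Pi, \Omega_{K \setminus u}, \Omega_u) \approx_\delta
   (\Pi, \Omega_{K \setminus u}, \Omega_u^*)$.
\end{lemma}
\begin{proof}
  Let $u \in K_a$, and let $\Gamma$ consist of $\Pi^\circ$ and the sketch
  of $\iota(u)$.  The rest of $\Pi$ is determined by $\iota$, $H$ and
  $\Omega_{K \setminus u}$.  It suffices to find a randomized map $\psi$
  with
  \begin{align}\label{eq:psi}
    (\Gamma, \Omega_{K \setminus u}, \Omega_u) \approx_\delta
    (\Gamma, \Omega_{K \setminus u}, \psi(\Gamma)).
  \end{align}
  Indeed, $\Omega_u^*$ has the conditional distribution of $\Omega_u$
  given $\Gamma$, so replacing $\psi(\Gamma)$ by $\Omega_u^*$ at most
  doubles the error.

  \emph{Step 1: an experiment in which $u$ has a uniform row.}
  Draw $X$, the set $\Lambda$, and a uniform label
  $w \in V_a \setminus \Lambda$.  In each pool, draw a uniformly random
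  list of distinct labels outside $\Lambda \cup \{w\}$.  The list has
  length $\abs{K_a}-1$ in $V_a$ and length $4m$ in every other pool.  Let
  $C$ denote these lists, and let $x$ be the string of entries between
  $w$ and $C$.  Call $x$ \emph{good} if it has at least $m$ zeros and $m$
  ones on each list outside $V_a$.  By Hoeffding's inequality, this fails
  with probability at most $2ce^{-m/2} = O(\delta)$.

  Put $\iota(u) = w$, and assign the vertices of $K \setminus u$ to slots
  in the lists of their pools, by a fixed rule depending on $x$.  When
  $x$ is good, let the rule make row $w$ agree with $H_u$.  Read $\Gamma$
  and the masks from $X$, using $f_w(X_w)$ as the sketch of $w$.  Call
  this experiment $Q$.

  \emph{Step 2: comparison with the true distribution.}
  In $Q$, the string $x$ is uniform, and $(\iota,\Lambda,X_\Lambda)$ is
  independent of it and has its true distribution.  Fix all of these,
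  with $x$ good.  The unused slots hold a uniformly random tuple $\Delta$
  of unexposed fillers.  Let $y$ be the part of row $w$ on the unexposed
  fillers.  It is a uniform string with a pattern from $x$ written on
  $\Delta$.  Let $Q_0$ be the same experiment with $x$ conditioned to be
  good and with this overwriting omitted.  In $Q_0$, the pair
  $(\Gamma,\Omega_K)$ has its true distribution, and it is independent of
  $(C,x)$ given $(\iota,\Lambda)$.

  In $Q_0$, the pair $(\Gamma,\Omega_{K \setminus u})$ has on average at
  most $2s + 4cs$ bits of information about $y$.  The sketch of $w$
  accounts for $2s$ bits.  For the rest, fix $\iota$ on $K \setminus u$
  and the rows of $X$ at these labels and at $\Lambda$.  The sketches of
  the fillers are part of the $2csN$-bit string
  \[
    W = (f_p(X_p))_{p \in V},
  \]
  and each remaining entry lies in row $w$ with probability at most
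  $2/N$, so Lemma~\ref{lem:index} applies.  Lemma~\ref{lem:overwrite} now
  shows that
  \begin{align}\label{eq:QQ}
    \text{each of $(\Gamma,\Omega_K)$ and
    $(C,x,\Gamma,\Omega_{K \setminus u})$ changes by $O(\delta)$ from $Q$
    to $Q_0$.}
  \end{align}

  \emph{Step 3: conditional independence in $Q$.}
  Let $T$ consist of all entries of $X$ that touch $C$, and put
  \[
    S = (f_p(X_p))_{p \notin C}, \qquad Z = (C, w, \Lambda, X_\Lambda, S, x).
  \]
  We claim that in $Q$,
  \begin{align}\label{eq:pin}
    I(X_w; T \mid Z) = O(cms/N).
  \end{align}
  Fix $C$, the exposed labels outside $V_a$, and a random ordering
  $p_1,p_2,\dots$ of $V_a \setminus C$.  We may take the exposed labels
  of $V_a$ to be $p_1,\dots,p_t$ and take $w = p_{t+1}$, with $t$ uniform
  in $\{0,\dots,\tau-1\}$ for $\tau = \floor{N/4}$.  Let $F_t$ consist of
  the rows at $p_1,\dots,p_t$ and at the exposed labels outside $V_a$.
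  Let $x_t$ be the entries between $p_{t+1}$ and $C$, and put
  $\varphi_t = I(T;S \mid F_t)$.

  The string $x_t$ is part of both $T$ and $X_{p_{t+1}}$, and these two
  are independent given $(F_t,x_t)$.  The chain rule therefore gives
  \begin{align*}
    \varphi_t &= I(T;S \mid F_t,x_t) + I(x_t;S \mid F_t),\\
    \varphi_{t+1} = I(T;S,X_{p_{t+1}} \mid F_t,x_t)
      &= I(T;S \mid F_t,x_t) + I(X_{p_{t+1}};T \mid S,F_t,x_t).
  \end{align*}
  Subtracting and averaging over $t$, we bound the left side
  of~\eqref{eq:pin} by the expectation of
  \[
    \varphi_\tau/\tau + I(x_t;S \mid F_t).
  \]
  Both terms can only increase when $S$ is replaced by $W$.  Given the
  exposed labels, an unexposed entry lies in $T$ with probability
  $O(m/N)$ and in $x_t$ with probability $O(m/N^2)$.  By
  Lemma~\ref{lem:index}, both terms have expectation $O(cms/N)$.  This
  proves~\eqref{eq:pin}.

  To finish, note that $(C,x,\Gamma,\Omega_{K \setminus u})$ is a
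  function of $(Z,T)$.  By~\eqref{eq:pin} and Pinsker's inequality, its
  joint distribution with $X_w$ changes by $O(\delta)$ if $X_w$ is
  resampled given $Z$ alone.  Also, $Z$ is a function of $(C,x,\Gamma)$.
  So let $\psi$ draw $(C,x)$ given $(\iota,\Lambda)$ as in $Q_0$, draw
  $X_w$ given $Z$ as in $Q$, and return its entries on the fillers.
  Together with~\eqref{eq:QQ}, this gives~\eqref{eq:psi}.
\end{proof}

Redrawing one mask does not use the others.  Hence any $j$ masks can be
redrawn independently, at a total cost of $O(j\delta)$.

\paragraph{Naming a mask.}
A redrawn mask has a short description.  For an integer $\lambda \ge 1$,
take a public list of $L = 2^{2s}\lambda$ independent samples from
$\rho_u$, and select the first that gives the required sketch.  If none
does, select the first sample.  Let $q_z$ be the probability that a
sample gives the sketch $z$.  Under $H$, the required sketch has this
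same distribution, so the search fails with probability
\begin{align}\label{eq:name}
  \sum_{z \in \{0,1\}^{2s}} q_z (1-q_z)^L \le 2^{2s}/L = 1/\lambda .
\end{align}
The index of the selected sample has $2s + \ceil{\log \lambda}$ bits.

\paragraph{Two rounds.}
We can now repeat the proof of Lemma~\ref{lem:one} underneath a layer of
padding.

\begin{lemma}\label{lem:two}
  Consider a tower of height two with at most $c$ parts and
  $k_1 \ge \max(s,\log N_2)$.  For every integer $\lambda \ge 1$, a
  two-round protocol has advantage
  \[
    O\bigg( \frac{c^2 k_1}{\sqrt{N_2}} + \frac1\lambda
      + \sqrt{\frac{s+\log\lambda}{N_1}} \bigg).
  \]
\end{lemma}
\begin{proof}
  Fix the coins.  Let $A$ be the union of the two pools of $H_1$, and let
  $E'$ and $(D'_v)_{v \in A}$ be its environment.  As in
  Lemma~\ref{lem:one}, $H_1$ is determined by a uniform bipartite graph
  $Y$ on $A$ and an independent uniform pair $(i,j)$, with $b = Y_{ij}$.
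  Write $H^{ij}$ for this graph.  Let $H^\circ$ be the graph in which
  \emph{every} $v \in A$ is joined to $D'_v$.  It does not depend on
  $(i,j)$.  We apply the preceding lemmas to the outer padding, with
  $K = A \cup E'$ and $m = k_1$.

  Alice holds $Y$.  The public coins supply the outer $\iota$, $\Lambda$
  and $X$, and for each $v \in A$ a list of samples from $\rho_v$.  Alice
  computes $\Pi$ for the padding of $H^\circ$.  For each $v \in A$ she
  sends:
  \begin{enumerate}
    \item the sketch of $\iota(v)$;
    \item the name of a mask $\Omega_v^*$, redrawn as if the row of $v$
      consisted of $Y_v$ and no edges to $E'$;
    \item the second-round message of $\iota(v)$ with mask $\Omega_v$ and
      its row in $H^\circ$;
    \item the second-round message of $\iota(v)$ with mask $\Omega_v^*$
      and the row used in item~2.
  \end{enumerate}
  These are $O(N_1(s+\log\lambda))$ bits, and the public coins are
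  independent of $Y$.  By Lemma~\ref{lem:index} and Pinsker's inequality,
  Bob, who holds $(i,j)$, can guess $Y_{ij}$ with advantage only
  $O(\sqrt{(s+\log\lambda)/N_1})$.

  It remains to show that Bob can simulate the observer.  He knows $\Pi$,
  since the sketches outside $\iota(A)$ do not involve $Y$.  He uses the
  masks $\Omega_i^*$, $\Omega_j^*$ and $\Omega_{A \setminus \{i,j\}}$.
  Fix $Y$, $i$ and $j$.  The graphs $H^\circ$ and $H^{ij}$ differ only in
  edges from $i$ and $j$ to $E'$.  So at most $2c$ applications of
  Lemma~\ref{lem:star} show that $(\Pi,\Omega_{A \setminus \{i,j\}})$ is
  within $O(c\delta)$ of its distribution under $H^{ij}$.  The rows used
  to redraw the masks of $i$ and $j$ are their rows in $H^{ij}$.  By
  Lemma~\ref{lem:mask} and~\eqref{eq:name}, Bob's version of
  $(\Pi,\Omega_A)$ is within $O(c\delta + 1/\lambda)$ of the true one.

  Bob now samples the edges that do not touch $\iota(A)$, from their
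  conditional distribution given $(\Pi,\Omega_A)$ under $H^{ij}$.  This
  distribution does not depend on $Y$, because the only sketches that
  involve $Y$ are those of $\iota(A)$, and they involve none of these
  edges.  He computes the second-round messages outside $\iota(A)$, and
  takes the others from Alice.  Jointly with $Y$, the result is within
  $O(c\delta + 1/\lambda)$ of the observer's view.
\end{proof}

\paragraph{Removing a layer.}
Redrawing all the masks removes one layer of padding together with one
round.

\begin{lemma}\label{lem:peel}
  Let $k = \abs{K} \ge \max(s,\log N)$ and $r \ge 2$.  For each
  $r$-round protocol of bandwidth $s$ on the padding, there is an
  $(r-1)$-round protocol on $K$ of bandwidth $3s+\ceil{\log N}$ with the
  following property.  For every $c$-partite $H$, its blackboard and
  coins determine a sample of the original blackboard, coins and
  injection $\iota$, up to total variation distance
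  $O(c^2k^2/\sqrt N)$.
\end{lemma}
\begin{proof}
  The public coins supply the original coins, a sample of $\Pi$ for the
  padding of the \emph{empty} graph on $K$, and the lists of masks with
  $\lambda = N$.  In the new first round, player $u$ redraws its mask
  using $H_u$.  It writes the name of this mask, and the message that
  $\iota(u)$ would send in the original second round.

  Take $m = k$.  At most $ck$ applications of Lemma~\ref{lem:star} show
  that $\Pi$ is within $O(ck\delta)$ of its distribution under $H$.  By
  Lemma~\ref{lem:mask} and~\eqref{eq:name}, the same holds for
  $(\Pi,\Omega_K)$.

  All masks are now public.  Given $(\Pi,\Omega_K)$, the distribution of
  the edges among the fillers does not depend on $H$, so the players
  sample these edges with public coins.  Everyone can then compute the
  messages of the fillers and of the environment, in the original second
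  round and in every later one.  Player $u$ continues to act as
  $\iota(u)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
  Let $r \ge 2$, and let $\lambda = 2^{Cr}$ for a large integer constant
  $C$.  Build the hard graph $G_r$ with
  \[
    N_1 = \lambda\, 4^r s, \qquad N_2 = \lambda k_1^2, \qquad
    N_\ell = \lambda k_{\ell-1}^4 \quad (3 \le \ell \le r).
  \]
  Then $k_{\ell-1} \ge \max(4^r s, \log N_\ell)$ for all $\ell \ge 2$.
  Suppose that $k_r \le n$.  By Lemma~\ref{lem:reduction}, the protocol
  has advantage at least $2^{-r}/6$ on a tower with $c \le 2^{r+1}$
  parts.

  Apply Lemma~\ref{lem:peel} to the top $r-2$ layers in turn.  If there
  are any, then $s \ge \log n$, so each application multiplies the
  bandwidth by at most $4$.  The lemma holds for every fixed inner graph,
  and so also jointly with $b$ and the inner injections.  Each
  application thus reduces the advantage by $O(c^2/\sqrt\lambda)$.
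  Applying Lemma~\ref{lem:two} to what remains gives
  \[
    2^{-r}/6 \le O\big(rc^2/\sqrt\lambda + \sqrt{(\log\lambda)/\lambda}\big),
  \]
  which is false for large $C$.  Hence $k_r > n$.

  For some $\mu = 2^{O(r)}$ we have $k_1 \le \mu s$, $k_2 \le \mu k_1^2$
  and $k_\ell \le \mu k_{\ell-1}^4$.  It follows that
  $\mu k_2 \le (\mu^2 s)^2$ and $\mu k_\ell \le (\mu k_{\ell-1})^4$.
  Therefore
  \[
    n < k_r \le (\mu^2 s)^{2 \cdot 4^{r-2}},
  \]
  or $s \ge 2^{-O(r)} n^{8/4^r}$.  For $r = 2$ this is $\Omega(\sqrt n)$.
\end{proof}

\appendix
\section{Overwriting random positions}\label{app:overwrite}

\begin{proof}[Proof of Lemma~\ref{lem:overwrite}]
  We may assume $h \le g$.  Let $n_j$ count the positions in block $j$
  that hold the bit $\pi_j$.  The density of $y^\pi$ with respect to the
  uniform distribution is $\prod_j (2n_j/g)$, which has second moment
  $(1+1/g)^h$.  So $y^\pi$ is within $O(\sqrt{h/g})$ of $y$, proving the
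  first claim.

  Given $y^\pi$, the positions $\Delta_j$ are independent, and each is
  uniform among the $n_j$ matching positions of its block.  Apply this
  rule to $y$ instead, choosing uniformly from the block when $n_j = 0$,
  and call the result $\Delta'$.  Then
  $(\Delta,y^\pi) \approx_\eps (\Delta',y)$, and by symmetry $\Delta'$
  has the same distribution as $\Delta$.  By Pinsker's inequality, it
  remains to show that $I(\Delta';\Phi(y)) = O((h+\sigma)/g)$.

  Let $y^{(j)}$ be block $j$ of $y$, and put
  $Z_j = (\Phi(y), y^{(1)},\dots,y^{(j-1)})$.  Since the blocks are
  independent,
  \begin{align}\label{eq:blocks}
    I(\Delta';\Phi(y)) \le \sum_j I(\Delta'_j;Z_j)
    \qquad\text{and}\qquad
    \sum_j I(y^{(j)};Z_j) \le \sigma .
  \end{align}
  For $p$ in block $j$, write
  $\Pr[\Delta'_j = p \mid y] = \frac2g \mathbf{1}[y_p = \pi_j] + e_p$.
  We always have $\sum_p e_p^2 \le 1$, and when $n_j > 0$,
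  \[
    \sum_p e_p^2 = \frac{(g-2n_j)^2}{g^2 n_j}.
  \]
  Since $\E(g-2n_j)^2 = g$ and $\Pr[n_j < g/4] \le e^{-g/8}$, it follows
  that $\E\sum_p e_p^2 = O(1/g^2)$.

  Let $\mu_p = \Pr[y_p = \pi_j \mid Z_j]$.  Bounding relative entropy by
  $\chi^2$ divergence gives
  \begin{align*}
    I(\Delta'_j;Z_j)
    &\le O(g) \sum_p \E\Big( \frac{2\mu_p-1}{g} + \E[e_p \mid Z_j] \Big)^2\\
    &\le O(1/g)\Big( 1 + \sum_p \E(2\mu_p-1)^2 \Big)
    \le O(1/g)\big( 1 + I(y^{(j)};Z_j) \big).
  \end{align*}
  The last step uses Pinsker's inequality and the independence of the
  bits $y_p$.  Summing over $j$ and using~\eqref{eq:blocks} completes the
  proof.
\end{proof}

\end{document}
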